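# The Lukyanov integral computes the one-point function of the Sinh-Gordon model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lukyanov conjectured that the expectation value of an exponential field in the Sinh-Gordon model on a cylinder is the large-$N$ limit of a ratio of sinh-model partition functions. We prove this for the probabilistic path integral, for every radius, every admissible charge and every coupling below an absolute constant. The one-point function is also shown to be a ratio of Fredholm determinants built on the thermodynamic Bethe Ansatz. The proof rests on closed Schwinger–Dyson equations for the averaged Weyl function of the quantum monodromy matrix.

## An opening discussion

Borot, Guionnet and Kozlowski [BGK] undertook the analysis of the sinh-model with a quantum field theory in view. According to Lukyanov [L], the constant term in the large-$N$ expansion of a ratio of two such integrals is the finite volume expectation value of an exponential field in the Sinh-Gordon model.

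This conjecture makes two assertions: that a limit exists, and that the limit is the field theoretic quantity. The first was recently obtained by Wang [W]. The second became a precise question when Guillarmou, Gunaratnam and Vargas [GGV] constructed the path integral on the cylinder. These authors considered a link between their construction and [BGK] to be out of reach.

**The purpose of this paper is to prove the second assertion, for all radii and all admissible charges, when the coupling $b$ is smaller than an absolute constant $b_0$.**

The result is an exact identity at fixed $b$. We do not treat $b_0<b<1$.

Section 1 reviews earlier work and fixes notations. Section 2 states the result and outlines the proof. The *first part of the proof*, in Section 3, shows that the ground state diagonalises a transfer matrix. The *second part*, in Sections 4 and 5, derives Schwinger–Dyson equations and relates their unknowns to one-point functions. The *third part*, in Sections 6 and 7, solves these equations and concludes. The Appendix gathers the results that we quote and one auxiliary lemma.

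## 1. Introduction

### 1.1 Separation of variables and multiple integrals

Lukyanov arrived at his integral by a heuristic use of Sklyanin's separation of variables [S]. Its weight is the square of a Baxter function, which he guessed from the thermodynamic Bethe Ansatz (TBA). That function was studied further by Al. Zamolodchikov [Z] and, from a lattice model, by Bytsko and Teschner [BT, T2].

The expansion of [BGK] concerns a rescaled sinh-model with a fixed potential. Dworaczek Guera and Kozlowski [DK] constructed the equilibrium measure for Lukyanov's potential. Wang [W] computed the limit of the ratio as a Fredholm determinant, and left open its identification with a one-point function.

### 1.2 The one-point function in field theory

LeClair and Mussardo [LM] proposed a low temperature series for the same quantity. Negro and Smirnov [NS] conjectured that its behaviour under a shift of the charge by $b$ is governed by the resolvent of a deformed TBA kernel. On the rigorous side, [GGV] defines the model on the cylinder and proves that its Hamiltonian has discrete spectrum, while [ABBD] studies it on the plane. We know of no earlier exact formula for a one-point function of the path integral at finite radius.

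### 1.3 Notations and basic definitions

We set
$$Q=b+b^{-1},\qquad \nu=b/Q,\qquad \tilde\nu=1-\nu=1/(bQ),\qquad \varsigma=i\pi\nu,\qquad \mathfrak q=e^{i\pi b^2}.$$
The coupling $b$ is small throughout. In exponents $Cb^2$ and in powers $C^n$ or $(Cb)^n$, the constant $C$ is absolute. Other constants may depend on $b$, $\mu$ and the vectors at hand, but never on a cutoff. We write $[\mathfrak f(k)]$ for the operator that multiplies $e^{ik\theta}$ by $\mathfrak f(k)$.

Write $\theta=x+iy$. A holomorphic function $F$ has *order one* if, for each $\beta>1$, $\log|F|\le Ce^{\beta|x|}$ on every closed horizontal strip. We use the following classical facts.

- The Phragmén–Lindelöf principle (PL) applies to $F$ in strips of width less than $\pi$.
- If $F\not\equiv0$ is entire, the integrals of $|\log|F||$ over unit squares are $O(e^{\beta|x|})$. Entire quotients of such functions therefore have order one.
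- Let $F$ be entire with period $\varsigma$ or $i\pi\tilde\nu$. It is a Laurent series of order less than $1/2$ in $e^{2\theta/\nu}$ or $e^{2\theta/\tilde\nu}$, hence a monomial times a genus zero product. It is a Laurent polynomial if its averages over unit segments of one horizontal line grow at most exponentially.

## 2. Main result and strategy of proof

### 2.1 The model of interest

The action is $\int\frac1{4\pi}|\nabla\varphi|^2+2\mu\cosh 2b\varphi$ on $\mathbb R\times(\mathbb R/2\pi R\mathbb Z)$. We recall the construction of [GGV], where $\gamma=2b$, for $R=1$.

The Hilbert space $\mathcal H$ consists of square integrable functions of a field $\varphi$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$. The mean $c$ of $\varphi$ carries Lebesgue measure, and $\varphi-c$ is Gaussian with covariance $G(x,x')=-\log|e^{ix}-e^{ix'}|$. The Hamiltonian is
$$H=H_0+\mu\mathcal V,\qquad H_0=-\tfrac12\partial_c^2+H_1,\qquad \mathcal V=\int_{\mathbb T}\big(:\!e^{2b\varphi}\!:+:\!e^{-2b\varphi}\!:\big)dx,$$
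where $H_1$ is the oscillator energy. Its lowest eigenvalue $E$ is simple, with a positive normalised eigenvector $\Psi$. For $|a|<Q/2$, the one-point function of $V_a=\,:\!e^{2a\varphi(0)}\!:$ is
$$\langle V_a\rangle_\mu=\int e^{2ac}\,\Psi\big(\varphi+2aG(\cdot,0)\big)^2>0 .$$
For general $R$ one has $\langle V_a\rangle_{R,\mu}=R^{2a^2}\langle V_a\rangle_{\mu R^{2bQ}}$.

### 2.2 The one-point function

For $r>0$, let $Y$ be the unique bounded positive solution [FKS] of the TBA equation
$$\log Y=-r\cosh\theta+\Big[\frac{\cosh\pi(\frac12-\nu)k}{\cosh(\pi k/2)}\Big]L,\qquad L=\log(1+Y).\tag{2.1}$$
Put $\mathfrak n=Y/(1+Y)$ and
$$\log\mathcal Q=-\frac{r\cosh\theta}{2\sin\pi\nu}+\Big[\frac1{2\cosh(\pi k/2)}\Big]L.\tag{2.2}$$
Lukyanov's integral is
$$\mathfrak z_N(a,r)=\int_{\mathbb R^N}\prod_{j<l}\sinh\frac{\theta_j-\theta_l}{\nu}\sinh\frac{\theta_j-\theta_l}{\tilde\nu}\;\prod_{j=1}^N\mathcal Q(\theta_j)^2e^{2Qa\theta_j}\,d^N\theta .$$
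For a function $\mathcal B$ on $\mathbb R$ that decays faster than any exponential, let $D_{\mathcal B}(a)=\det(1-\mathcal K_a)$, where
$$\mathcal K_a(\theta,\theta')=\frac1{2\pi i}\bigg(\frac{e^{2\pi ia/Q}\,\mathcal B(\theta)}{\sinh(\theta-\theta'-\varsigma)}-\frac{e^{-2\pi ia/Q}\,\overline{\mathcal B(\theta)}}{\sinh(\theta-\theta'+\varsigma)}\bigg).\tag{2.3}$$

**Theorem 2.1.** *There is $b_0>0$ with the following property. For $0<b\le b_0$ and $\mu>0$ there exist $m>0$ and a positive function $\mathcal G$, both independent of $R$, such that for all $R>0$ and $|a|<Q/2$,*
$$\langle V_a\rangle_{R,\mu}\;=\;\mathcal G(a)\,\frac{D_{\mathfrak n}(a)}{D_{\mathfrak n}(0)}\;=\;\mathcal G(a)\lim_{\substack{N\to\infty\\ N\text{ odd}}}\Big(\frac{r}{c_bN}\Big)^{2a^2}\frac{\mathfrak z_N(a,r)}{\mathfrak z_N(0,r)} .$$
*Here $r=2\pi mR$ and $c_b=\pi^{-1/2}\,\Gamma(\nu/2)\,\Gamma(\tilde\nu/2)\sin\pi\nu$.*

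The equality of the two outer members is Lukyanov's conjecture, in which the $R$-independent factor is left free. For $\mathcal B=\mathfrak n$, (2.3) is the deformed kernel of [NS]. The first equality does not use [W].

The first Fredholm coefficient gives
$$\langle V_a\rangle_{R,\mu}=\mathcal G(a)\Big(1+\frac{4\sin^2(\pi a/Q)}{\pi\sin\pi\nu}K_0(r)+O(e^{-2r})\Big),$$
in agreement with [LM]. Thus $\mathcal G(a)$ is the infinite volume limit, and $m$ is the mass that governs finite size corrections. We do not compute their closed forms.

### 2.3 The overall strategy of the proof

We place an integrable lattice model inside $\mathcal H$ by smearing the field. It is of Izergin–Korepin type [IK], and approximates the monodromy matrix built from chiral vertex operators in [BLZ]. A screening estimate shows that $\Psi$ is an approximate eigenvector of its transfer matrix.

The monodromy matrix is also the transfer matrix of an electrical ladder whose resistances are positive operators. The impedance of this ladder is its Weyl function. Its expectation $u_a$, taken with $V_a$ inserted, satisfies closed difference equations. At the two ends of the spectral axis, $u_a$ measures $\langle V_{a\pm b/2}\rangle$. Positivity of the impedance forces the TBA and then determines $u_a$. This yields the behaviour of $\langle V_a\rangle$ under $a\mapsto a+b$.

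The reflection relation, predicted in [FLZZ], supplies a second period $Q$. Two incommensurate periods fix the answer, as they do for the DOZZ formula [T1, KRV].

## 3. The ground state and the transfer matrix

*We bound wave functions under complex shifts of the field, sum the series defining the transfer matrix, and obtain the eigenvalue equation and Baxter's equation.*

### 3.1 A priori bounds

Let $P_\tau$ be the Poisson semigroup. Under $\mathbb E_\varphi$, let $\varphi_\tau=P_\tau\varphi+\mathsf Y_\tau$, where $\mathsf Y$ is the Dirichlet free field on the half-cylinder. Let $\mathcal M_\pm$ be the chaos measures $:\!e^{\pm2b\varphi_\tau}\!:$ on the slab $0<\tau<1$, and let $\mathcal M$ be the total mass of their sum. Then $e^{-H}F(\varphi)=\mathbb E_\varphi[F(\varphi_1)e^{-\mu\mathcal M}]$. Put
$$\mathcal Z(\varphi)=\mathbb E_\varphi[e^{-\mu\mathcal M}],\qquad \mathcal E=e^{-H}(L^2\cap L^\infty).$$
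The space $\mathcal E$ is dense and invariant under the semigroup, so it is a core for $H$.

**Lemma 3.1.** *$\Psi\in\mathcal E$.*

*Proof.* Let $F=\mathbf 1_{|c|\le1}$. By Prékopa's theorem, applied to regularised chaos, $e^{-\tau H}F$ is even and log-concave. It is thus bounded by its value at $0$, which is at most $C\|e^{-(\tau-1)H}F\|\le Ce^{-\tau E}$. Letting $\tau\to\infty$ shows that $\Psi$ is bounded. ∎

For bounded $k$, let $\tilde k$ be harmonic on the slab, equal to $k$ at $\tau=0$ and to $0$ at $\tau=1$. The function $P_\tau k-\tilde k$ has Dirichlet norm at most $C\|k\|_1$. Let $\mathcal R_k$ be its Cameron–Martin density. For $\Phi=e^{-H}F\in\mathcal E$,
$$\Phi(\varphi+k)=\mathbb E_\varphi\Big[F(\varphi_1)\,\mathcal R_k\exp\Big(-\mu\sum_\pm\int e^{\pm2b\tilde k}d\mathcal M_\pm\Big)\Big].$$
This continues analytically to $\|\operatorname{Im}k\|_\infty\le1/(2b)$. For real $k$ with $\|k\|_\infty\le 1/(2b)$, Cauchy–Schwarz gives
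$$|\Phi(\varphi+ik)|\le C\mathcal Z(\varphi)^{1/2}.\tag{3.1}$$
If $k'$ is complex and $\|k\|_\infty,\|k'\|_\infty\le1$, it also gives
$$|\Phi(\varphi+ik+k')-\Phi(\varphi+ik)|\le C\mathcal Z(\varphi)^{1/2}\Big(\|k'\|_1+\sum_\pm\mathbb E_\varphi\!\int|\tilde k'|\,d\mathcal M_\pm\Big)^{1/2}.\tag{3.2}$$

**Lemma 3.2 (screening).** *Take disjoint discs in the slab, with radii $\varrho_l$. Let $\varpi_l$ be the Poisson kernels of their centres, and $\mathsf Y_l$ the averages of $\mathsf Y$ over their boundaries. For signs $e_l$ and numbers $\gamma_l\ge0$,*
$$\mathcal Z(\varphi)^{1/2}\le\prod_lC_{\gamma_l}\big(\mu\varrho_l^{2bQ}\big)^{-\gamma_l/2}\cdot\exp\Big(-b\sum_le_l\gamma_l\,\varphi(\varpi_l)+b^2\operatorname{Var}\sum_le_l\gamma_l\mathsf Y_l\Big),$$
*where $C_\gamma$ depends only on $\gamma$, and $C_0=1$.*

*Proof.* Keep only $\mathcal M_{e_l}$ in the $l$-th disc, and condition on the field outside the discs. In each disc the field is a harmonic function plus an independent Dirichlet field. The conditional expectation is a log-concave and rotation invariant functional of the harmonic function. It therefore increases when this function is replaced by its value at the centre. Now rescale each disc to the unit disc, whose chaos mass satisfies $\mathbb E\,e^{-t\mathcal M_{\mathbb D}}\le C_\gamma^2t^{-\gamma}$ by Theorem A.1. ∎

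One fixed disc centred at $\tau=0.9$, with $e=\operatorname{sgn}c$, makes $\mathcal Z$ decay in $c$ at any prescribed exponential rate. We always include this disc when integrating over $c$.

Let $\dot\varphi$ be the conjugate field, with $[\varphi(x),\dot\varphi(x')]=2\pi i\,\delta(x-x')$. For smooth real $h,\sigma$, put
$$W(h,\sigma)=\exp\big(b\varphi(h)+b\dot\varphi(\sigma)\big).$$
This operator shifts the field by $-2\pi ib\sigma$. Its domain contains $\mathcal E$ when $4\pi b^2\|\sigma\|_\infty<1$. A shift of Gaussian contours gives
$$\langle\Phi,W(h,\sigma)\Phi'\rangle=e^{\frac{b^2}2G(\sigma',\sigma')}\int e^{b\varphi(h)}\,\overline{\Phi(\varphi-i\pi b\sigma)}\;\Phi'(\varphi-i\pi b\sigma).\tag{3.3}$$
Let $G^\pm=G(1\pm P_{2\tau})$, and let $\mathbb E^-$ be the centred Gaussian law with covariance $G^-$. At a constant field $\eta$, and for $\tau\ge0$, one has likewise
$$(e^{-\tau H_1}W(h,\sigma)\Psi)(\eta)=e^{\frac{b^2}2G^+(\sigma',\sigma')-i\pi b^2\int hP_{2\tau}\sigma}\;\mathbb E^-\Big[e^{b(\eta+\varphi)(h)}\,\Psi\big(\eta+\varphi-i\pi b(1+P_{2\tau})\sigma\big)\Big].\tag{3.4}$$

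### 3.2 A tree bound

Let $\epsilon=\pi/N$, where $N$ is a power of $2$. Let $f$ be a fixed even smooth probability density, rescaled so that its support lies in $(-\epsilon/4,\epsilon/4)$. Set
$$\mathsf z=e^{-b^2G(f,f)}\asymp\epsilon^{b^2},\qquad \kappa=(\mu\sin\pi b^2)^{1/2}.$$

A *configuration* is an even number $n$ of points $x_i\in\mathbb T$, with signs $e_i$ and $s_i$. We require at most four points in each arc of length $\epsilon$, and $|\sum_{x_i\in I}s_i|\le4$ for every arc $I$.

Each point carries a density $f_i$ centred within $4\epsilon$ of it. This is a translate of $f$, or of the analogous density for $N/2$, and $\mathsf z_i$ denotes the corresponding factor. Put $h=\sum e_if_i$, and let $\sigma'=-\sum s_if_i$ with $\|\sigma\|_\infty\le4$. The *amplitude* $J$ is $\prod(\kappa\mathsf z_i)$ times (3.3) or (3.4), with $\eta$ in a bounded set.

A *pair* consists of two coinciding points with equal $e$ and opposite $s$. A configuration is *good* if, apart from at most one marked pair, its points are $\sqrt\epsilon$ apart.

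Let $d_i=\max(\epsilon,\min_{j\ne i}|x_i-x_j|)$. Let $I_i\ni x_i$ be the dyadic arc with $d_i/2<|I_i|\le d_i$. The dyadic arcs that contain some $I_i$ form a tree $\mathcal T$ whose leaves are the $I_i$.

Let $l^\pm(I)$ be the number of points of $I$ with $e_i=\pm1$, capped at $4$. If $I$ is not a leaf and has halves $I',I''$, put $\gamma^\pm(I)=l^\pm(I')+l^\pm(I'')-l^\pm(I)$. At leaves put $\gamma^\pm=0$. With $l=l^++l^-$ and $\gamma=\gamma^++\gamma^-$, telescoping gives
$$\prod_i|I_i|\prod_{I\in\mathcal T}|I|^{-\gamma(I)}=(2\pi)^{l(\mathbb T)}\prod_{I\in\mathcal T,\,I\neq\mathbb T}2^{-l(I)}.\tag{3.5}$$
Define
$$\mathfrak D=(Cb)^n\,e^{Cb^2|\mathcal T|}\prod_{I\in\mathcal T}|I|^{-\gamma(I)}.$$

**Lemma 3.3.** *One has $|J|\le C\mathfrak D$. For a good configuration, the amplitudes (3.3) attached to two choices of the $f_i$ differ by at most $Cn\epsilon^{1/3}\mathfrak D$.*

*Proof.* Place two disjoint discs of radius $|I|/100$ in each box $I\times(|I|/16,|I|/8)$. Give them the signs $\pm$ and the charges $\gamma^\pm(I)$, and call $\varpi_I^\pm$ their Poisson kernels. By (3.1) and Lemma 3.2, it remains to evaluate a Gaussian integral with the screened charge
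$$h_{\rm s}=h-\sum_{I,\pm}\pm\gamma^\pm(I)\varpi_I^\pm=\sum_ie_i(f_i-\varpi_{I_i}^{e_i})+\sum_{I,\pm}\pm\, l^\pm(I)(\varpi_I^\pm-\varpi_{\hat I}^\pm).$$
Here $\hat I$ is the parent of $I$, and $\varpi_{\hat{\mathbb T}}=0$.

Put $\rho_i=f_i-\varpi^+_{I_i}$. Modulo constants, $h_{\rm s}$ equals $\sum e_i\rho_i$ plus, for each $I\in\mathcal T$, boundedly many *dipoles*. A dipole is a difference of two Poisson kernels at scale and position $I$. The same holds for $-\sigma'$, with $\sum s_i\rho_i$.

In the coordinate $z$ of the unit disc,
$$G^\pm(\varpi_z,\varpi_{z'})=-\log|1-z\bar z'|\mp\log|1-e^{-2\tau}z\bar z'|,$$
whose mixed derivatives are $O(|1-z\bar z'|^{-2})$. Integrate them along paths that join the two ends of each dipole. For $\rho_i$ the path starts vertically. Note that $|I|+\operatorname{dist}(x_i,I)\ge d_i/2$ for all $I\in\mathcal T$. We find that the interaction of two terms attached to arcs $I$ and $I'$ is at most
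$$C\,|I||I'|\,\big(|I|+|I'|+\operatorname{dist}(I,I')\big)^{-2},$$
except for the self-energies of the $\rho_i$. The covariances of the $\mathsf Y_l$ obey the same bound. This matrix is bounded on $\ell^2$, by Schur's test with weight $|I|^{1/2}$.

Since $G^++G^-=2G$, it follows that, uniformly in $0\le\tau\le\infty$,
$$\tfrac12\big(G^-(h_{\rm s},h_{\rm s})+G^+(\sigma',\sigma')\big)=\sum_iG(\rho_i,\rho_i)+O(|\mathcal T|)=\sum_i\log\frac{d_i}\epsilon+O(|\mathcal T|).$$
The case $\tau=\infty$ corresponds to (3.3). Hence
$$|J|\le C\,C^n\kappa^n\mu^{-\sum\gamma(I)/2}\,e^{Cb^2|\mathcal T|}\prod_id_i^{b^2}\prod_I|I|^{-(1+b^2)\gamma(I)}.$$
Now $n-8\le\sum\gamma(I)\le n$ and $\kappa\le2b\sqrt\mu$. By (3.5), the factors with exponent $b^2$ have product at most $C^n$. This proves the first claim.

Next change the $f_i$ in a good configuration. We may assume $n\epsilon^{1/3}\le1$. The self-energies cancel against the $\mathsf z_i$. The two members of a pair do not interact, because $e_ie_j+s_is_j=0$. So the logarithm of the Gaussian prefactor changes by $O(n\sqrt\epsilon\,|\log\epsilon|)$.

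By Girsanov's theorem, the arguments of $\Phi$ and $\Phi'$ change by some $k'$ with $\|k'\|_\infty\le Cb$ and $\|k'\|_1\le Cn\epsilon|\log\epsilon|$. Apply (3.2), screening and Jensen's inequality. Each dipole has a bounded potential, so at height $\tau$
$$|G(\varpi_z,h_{\rm s})|\le C|\mathcal T|+C\log(2/\tau).$$
Under the Gaussian law tilted by $e^{b\varphi(h_{\rm s})}$, the mean of $\int|\tilde k'|d\mathcal M_\pm$ is thus at most $Ce^{2b|c|+Cb^2|\mathcal T|}\|k'\|_1$. The second claim follows. ∎

**Lemma 3.4.** *Sum over $n$, over the signs, and over configurations made of at most two ordered families of points. Integrate each point against a measure that gives mass at most $4|I|$ to each dyadic arc $I$ with $|I|\ge\epsilon$. Then the total of $(n+1)\mathfrak D$ is $O(1)$, and the configurations that are not good contribute $O(\epsilon^{1/40})$. If one adds a marked pair, integrated only once, both bounds are multiplied by $\epsilon^{-Cb^2}$.*

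*Proof.* We insert the extra weight $2^{|\mathcal T|/20}$. By (3.5), a tree with given occupation numbers then contributes at most $(Cb)^n\prod_I2^{1/10-l(I)}$.

Cut the tree into maximal chains of arcs containing the same points. There are at most $2n$ chains, arranged in one of $C^n$ shapes.

- A chain of length $k$ that carries two or more points has at most $2^k$ positions, and weight at most $2^{k/10-2k}$.
- A chain that carries one point has weight $2^{k/10-k}$. It has at most six positions, since $I_i$ lies within $2|I_i|$ of a point outside the top arc of the chain.

Both sums over $k$ converge. The total is at most $\sum_n(Cb)^n<\infty$. A configuration that is not good has $|\mathcal T|\ge\frac12\log_2(1/\epsilon)-C$, which gives the second bound.

A marked pair costs a factor $1/\epsilon$. This lowers $l(I)$ by one on the arcs that contain it. Arcs that contain a further point have $l\ge3$, so their chains remain summable. We omit the extra weight on the chain that carries the pair alone, and this chain then sums to $O(\epsilon^{-Cb^2})$. ∎

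### 3.3 The eigenvalue equation and Baxter's equation

A *path* is a function $\mathbb T\to\{\pm\frac12\}$ with $n$ jumps $x_i$, each marked with a sign $e_i$. Put $s_i=1$ at downward jumps and $s_i=-1$ at upward ones. Let $\sigma$ be the convolution of the path with $f$, and $h=\sum e_if(\cdot-x_i)$. To the path we attach the operator
$$(\kappa\mathsf z)^n\,\xi^{\sum e_is_i}\,W(h,\sigma).$$

Let $T_N(\xi)$ be the sum of these operators, with weights $(2\epsilon)^n$, over paths that jump down at odd multiples of $\epsilon$ and up at even ones. Let $T_N^0$ be the same sum without the paths that jump at $0$. Let $T_N'$ be the Lebesgue integral over paths whose jumps are at least $\epsilon$ apart.

**Proposition 3.5.** *There is a Laurent series $t$ in $\xi^2$, with nonnegative coefficients, such that for $\frac12\le|\xi|\le2$*
$$\|(T_N-t)\Psi\|+\|(T_N^0-t)\Psi\|\le C\epsilon^{1/80}.$$

*Proof.* Let $\Phi\in\mathcal E$, and let $T,T'$ be any two of $T_N$, $T_{N/2}$, $T_N'$. Then $\langle T\Phi,T'\Phi\rangle$ is a sum of amplitudes over two paths, multiplied by powers of $\xi$ and by a phase. On good configurations this phase depends only on the cyclic order and the signs. By Lemmas 3.3 and 3.4, all these scalar products agree up to $O(\epsilon^{1/40})$. In $\|(T_N-T_N^0)\Phi\|^2$ no configuration is good.

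So $T_N\Phi$, $T_N^0\Phi$ and $T_N'\Phi$ converge to a common limit $T\Phi$, at the rate $\epsilon^{1/80}$. It remains to prove that $\langle(H-E)\Phi,T\Psi\rangle=0$ for real $\xi$.

Let $\mathcal V_\epsilon=\mathsf z^2\sum_{e=\pm1}\int W(2ef(\cdot-x),0)\,dx$. Then $(\mathcal V-\mathcal V_\epsilon)\Phi\to0$ for all $\Phi\in\mathcal E$. It is therefore enough to show that $\langle\Phi,[H_0+\mu\mathcal V_\epsilon,T_N']\Psi\rangle\to0$.

The free equations of motion give, for each path,
$$i[H_0,W(h,\sigma)]=\sum_ie_is_i\,\partial_{x_i}W(h,\sigma).$$
After integration, only boundary terms remain, in which two neighbouring jumps are $\epsilon$ apart. They vanish unless both jumps carry the same sign $e$. Their coefficient is then $4e\sigma\kappa^2\mathsf z^2$, where $\sigma=\pm\frac12$ is the value of the path around the two jumps.

On the other hand, $i\mu[\mathcal V_\epsilon,W(h,\sigma)]$ inserts a pair of sign $e$. Away from the other jumps its coefficient is $-4e\sigma\mu\sin(\pi b^2)\,\mathsf z^2$.

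By the choice of $\kappa$, these coefficients are opposite. The two terms differ only by the choice of densities in the marked pair, and on configurations that are not good. By Lemmas 3.3 and 3.4 their sum is $O(\epsilon^{1/40-Cb^2})$.

Since $\mathcal E$ is a core and $E$ is simple, $T\Psi=t\Psi$. The coefficients of $t$ are nonnegative because each $W$ is a positive operator. ∎

The map $(h,\sigma)\mapsto(-h,\sigma)$ is induced by an antiunitary symmetry of $H$. Hence $t(\xi)=t(1/\xi)$. From now on we set
$$\xi=-ie^{\theta/\tilde\nu},\qquad F^\pm(\theta)=F(\theta\pm\varsigma/2).$$
Thus $F^\pm$ is obtained by $\xi\mapsto\mathfrak q^{\pm1/2}\xi$. The half-plane $\operatorname{Re}\xi>0$ is the strip $0<y<\pi\tilde\nu$.

**Proposition 3.6.** *Let $q(\theta)$ be the value of $\Psi$ at the constant field $Q\theta$. It is even, and positive on $\mathbb R$. Near $\theta=0$ it satisfies*
$$t\,q=q^{++}+q^{--}.\tag{3.6}$$
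*Moreover, for $|y|\le\pi\nu$ and with an absolute constant $c_0>0$,*
$$|q(\theta)|\le C\exp\big(-c_0\,\mu^{\tilde\nu/2}e^{|x|}\big).\tag{3.7}$$

*Proof.* Fix a path with distinct jumps. Its amplitude (3.4) has a joint limit as $(\epsilon,\tau)\to(0,0)$, locally uniformly in $\eta$. Indeed, the self-energies cancel exactly against $\mathsf z^n$, and the mutual energies converge. The phase tends to $1$, because $f$ and the Poisson kernel are even. After Girsanov's shift, the harmonic extension of the argument of $\Psi$ converges, and so do the chaos integrals in $L^1$.

By Lemmas 3.3 and 3.4, $(e^{-\tau H_1}T_N\Psi)(\eta)$ has a joint limit, continuous in $\eta$. Letting $N\to\infty$ first identifies it as $t\,\Psi(\eta)$.

Now take $\tau=0$. Summing over the $e_i$ gives a factor $\xi e^{-b\eta}+\xi^{-1}e^{b\eta}$ for each upward jump. This factor vanishes when $\eta=Q\theta$. Only the two constant paths remain, and they shift $\eta$ by $\pm i\pi b$. This is (3.6).

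For (3.7), use Lemma 3.2 with one disc of charge $1$ above each dyadic arc of length $\delta$. It gives
$$|q|\le C\big(C\mu^{-1/2}(\delta e^{|x|})^{-bQ}\big)^{2\pi/\delta}.$$
Choose $\delta$ so that the bracket lies between $1/8$ and $1/2$. ∎

## 4. The Schwinger–Dyson equations

*We read the monodromy matrix as a ladder of operator-valued resistors and derive closed equations for its averaged impedances.*

### 4.1 The ladder

In Sections 4 and 5, $f_j=f(\cdot-j\epsilon)$, $s_j=(-1)^{j+1}$, and $\vartheta_j=f*\mathbf 1_{[0,j\epsilon]}$. Put
$$X_j=2\epsilon\mathsf z\,W(s_jf_j,s_j\vartheta_j),\qquad \bar X_j=2\epsilon\mathsf z\,W(-s_jf_j,s_j\vartheta_j),$$
$$\alpha_j=\kappa(\xi X_j+\xi^{-1}\bar X_j),\qquad U=W(0,\tfrac12).$$

Let $M=\begin{pmatrix}\mathsf A&\mathsf B\\\mathsf C&\mathsf D\end{pmatrix}$ be the sum over lattice paths with prescribed values just right of $0$ (row) and just left of $0$ (column). A jump at $0$ carries no weight and no charge. The entries are symmetric for real $\xi$, and $\mathsf A+\mathsf D=T_N^0$.

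Let $\mathsf e_j$ be the matrix unit $e_{12}$ for odd $j$, and $e_{21}$ for even $j$. Merging the exponentials produces one factor $\mathfrak q^{-e_is_i/2}$ for each jump. Therefore
$$\prod_{j=1}^{2N-1}(1+\alpha_j\mathsf e_j)\cdot\begin{pmatrix}U&0\\0&U^{-1}\end{pmatrix}=M^-,\qquad (M^-)^{-1}=\begin{pmatrix}\mathsf D^+&-\mathsf B^+\\-\mathsf C^+&\mathsf A^+\end{pmatrix}.\tag{4.1}$$
The second identity follows from the first by taking adjoints of the entries, factor by factor.

Consider the equations
$$\binom{v_{j-1}}{i_{j-1}}=(1+\alpha_j\mathsf e_j)\binom{v_j}{i_j},\qquad v_j,i_j\in\mathcal H .$$
They are Kirchhoff's laws for a ladder. An odd site carries two resistors in series, and an even site carries two resistors to the ground, or *shunts*. Each resistor $\iota$ has resistance $z_\iota R_\iota$. Here $R_\iota$ is one of $X_j^{s_j}$ and $\bar X_j^{s_j}$, and $z_\iota$ is a positive multiple of $\xi^{\pm1}$. An end of a segment of the ladder is *open* if $i=0$ there, and *shorted* if $v=0$.

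A *monomial of degree $d$* is the exponential of a real combination, with $\ell^1$ norm at most $d$, of $b\varphi(f_0)$ and the exponents of $X_j,\bar X_j,U$. Conjugation by it multiplies each $R_\iota$ by a phase $e^{iO(db^2)}$. Let $\mathcal D_d$ be the common domain of the monomials of degree $d$. We only use $d\le200$, so that $\Psi\in\mathcal D_d$.

**Lemma 4.1.** *Let $|\arg\xi|\le\pi/8$. Take a segment that contains a shunt and prescribe the currents at both ends. Alternatively, take any segment, prescribe one current and short the other end. In both cases there is a unique solution, which depends continuously, in $\mathcal D_d$, on data in $\mathcal D_{d+2}$.*

*Proof.* Let $J_\iota$ be the current through $\iota$, and $y_\iota=R_\iota^{1/2}J_\iota$. Let $\mathcal Y$ be the closure of the vectors $(y_\iota)$ that come from cyclic flows with values in $\bigcap_d\mathcal D_d$. Let $y^0$ come from one flow with the given data. We seek $y\in y^0+\mathcal Y$ with $(z_\iota y_\iota)\perp\mathcal Y$. By Lax–Milgram, $y$ exists, is unique, and is holomorphic in the $z_\iota$ for $\operatorname{Re}z_\iota>0$.

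For a monomial $Z$ and real $\tau$, conjugation by $Z^{i\tau}$ amounts to multiplying each $z_\iota$ by $e^{\tau c_\iota}$, with $c_\iota=O(db^2)$. Continuing to $\tau=-i$ shows that $y_\iota$ lies in the domain of $Z$. The currents and voltage drops are therefore vectors of $\mathcal D_d$. ∎

For $\xi>0$ this gives the usual variational principles. The energy $\langle i_0,v_0\rangle$ is the minimum of the dissipated power over flows (Thomson). It is also the maximum, over voltages, of $2\operatorname{Re}\langle i_0,v_0\rangle$ minus the dissipated power (Dirichlet).

**Lemma 4.2.** *Let $|\arg\xi|\le\pi/8$, and let the right end be open or shorted. For every monomial $Z$, the norms $\|Zv_j\|$ and $\|Zi_j\|$ are nonincreasing in $j$. The mirror statement holds when the left end is open.*

*Proof.* Summing by parts, $\langle Zi_j,Zv_j\rangle=\sum\langle ZJ_\iota,Zz_\iota R_\iota J_\iota\rangle$, over the resistors to the right of $j$. Each term has argument at most $\pi/8+O(b^2)$ in modulus.

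Across a series resistor, $v$ is increased by $zRi$. The cross term $\langle Zv,ZzRi\rangle$ equals $ze^{iO(b^2)}\langle Z'v,Z'i\rangle$ for another monomial $Z'$. Its real part is therefore nonnegative. Shunts are treated in the same way. ∎

Consider the whole ladder, with $i_0=\chi$ and $i_{2N-1}=-U^{-1}\chi'$. Put $v'=U^{-1}v_{2N-1}$, and define
$$v_0=\mathsf m\chi+\mathsf G_{12}\chi',\qquad v'=\mathsf G_{21}\chi+\mathsf m'\chi'.$$
As a form, this operator matrix is holomorphic and has nonnegative real part on $\operatorname{Re}\xi>0$. It is Hermitian for $\xi>0$.

**Lemma 4.3.** *$\mathsf G_{21}^+=\mathsf G_{12}^-$. We denote this operator by $\mathsf G$.*

Formally $\mathsf G=\mathsf C^{-1}$. The lemma says that its two natural definitions agree.

*Proof.* We add sites on the left, and prove by induction both the claim and $\mathsf G\mathsf m^+=\mathsf m^-\mathsf G$. Each operator below loses a bounded number of degrees. An identity proved on a small space $\mathcal D_d$ extends by density, so the losses do not accumulate.

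For the last two sites, $\mathsf m=\alpha^{-1}$, $\mathsf G_{21}=U^{-1}\alpha^{-1}$ and $\mathsf G_{12}=\alpha^{-1}U^{-1}$, where $\alpha=\alpha_{2N-2}$. Both identities follow from $U\alpha^-=\alpha^+U$.

Let the index $0$ refer to the ladder before a site $j$ is added, and let $X=W(ef_j,s_j\vartheta_j)$. Conjugation by $X$ multiplies all later resistances by $\mathfrak q^{2e}$, and $U$ by $\mathfrak q^e$. By uniqueness,
$$X\mathsf m_0=\mathfrak q^{2e}\mathsf m_0X,\qquad X\mathsf G_0=\mathfrak q^e\mathsf G_0X.$$

For odd $j$, we have $\mathsf m=\mathsf m_0+\alpha_j$ and $\mathsf G=\mathsf G_0$. The step follows from $\mathsf G_0\alpha_j^+=\alpha_j^-\mathsf G_0$.

For even $j$, the relations above and the induction hypothesis give
$$\mathsf G_0(1+\alpha_j^+\mathsf m_0^+)=(1+\mathsf m_0^-\alpha_j^-)\mathsf G_0.$$
The two brackets have inverses $\mathsf S=1-\alpha_j^+\mathsf m^+$ and $\mathsf S'=1-\mathsf m^-\alpha_j^-$. Hence $\mathsf G_{21}^+=\mathsf G_0\mathsf S=\mathsf S'\mathsf G_0=\mathsf G_{12}^-$. Finally,
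$$\mathsf G\mathsf m^+=\mathsf S'\mathsf G_0\mathsf m_0^+\mathsf S=\mathsf S'\mathsf m_0^-\mathsf G_0\mathsf S=\mathsf m^-\mathsf G.\qquad∎$$

### 4.2 The equations

For $|a|\le b$, put
$$\mathsf V=e^{-\frac12(4a^2+b^2)G(f,f)}e^{2a\varphi(f_0)},\qquad \psi=\mathsf V^{1/2}\Psi,\qquad \omega=e^{i\pi ab},$$
$$u_a=\langle\psi,\mathsf m\psi\rangle,\qquad g_a=\langle\psi,\mathsf G\psi\rangle,\qquad p_a=\langle\psi,\mathsf B\psi\rangle .$$
Reflection of the circle, composed with complex conjugation, fixes $\psi$ and exchanges $\mathsf m$ with $\mathsf m'$. Hence
$$\operatorname{Re}\begin{pmatrix}u_a&g_a^+\\g_a^-&u_a\end{pmatrix}\ge0\qquad\text{for }\operatorname{Re}\xi>0.\tag{4.2}$$
Also $u_a(1/\xi)=u_{-a}(\xi)$, and $p_a$ is an odd Laurent polynomial with nonnegative coefficients.

**Proposition 4.4.** *For $\frac12<\xi<2$, up to errors that vanish as $N\to\infty$,*
$$t\,g_a=\omega^{-1}u_a^++\omega u_a^-,\tag{4.3}$$
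$$t\,(\omega^{-1}u_a^+-\omega u_a^-)=\omega^{-2}(g_a^{++}+p_a)-\omega^2(g_a^{--}+p_a),\tag{4.4}$$
$$\xi\,\partial_\xi t=4\pi\kappa\,(\xi p_{-b/2}-\xi^{-1}p_{b/2}).\tag{4.5}$$

*Proof.* We first bound the solution with input $\psi$ and open right end. Call $v_*$ its last voltage. For each monomial $Z$, (3.3) gives $\|Z\psi\|\le C\epsilon^{-Cb^2}$. Since $v_0=v_*+\sum_{j\text{ odd}}\alpha_ji_j$, Lemma 4.2 gives
$$\|Zv_0\|\le\|Zv_*\|+C\epsilon^{-Cb^2}.$$
That lemma and the identity in its proof also give $\sum_{j\text{ even}}\|Z'X_j^{1/2}v_*\|^2\le C|\langle Z'\psi,Z'v_0\rangle|$. Take $Z'=ZX_l^{-1/2}$, sum over even $l$, and group the term $(j,l)$ with the term $(l,j)$. This yields $\|Zv_*\|^2\le C\epsilon^{-Cb^2}\|Zv_0\|$. Hence $\|Zv_j\|\le C\epsilon^{-Cb^2}$ for all $j$.

Since $\mathsf V^{1/2}\mathsf A=\omega\mathsf A\mathsf V^{1/2}$ and $\mathsf V^{1/2}\mathsf D=\omega^{-1}\mathsf D\mathsf V^{1/2}$, Proposition 3.5 now implies
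$$\langle(\omega\mathsf A+\omega^{-1}\mathsf D-t)\psi,\chi\rangle\to0\qquad\text{for }\chi=\mathsf G\psi\text{ and }\chi=\mathsf m^-\psi.$$

In (4.1), move the factors onto $\psi$ one at a time. For $\chi\in\mathcal D_{50}$, the first rows of the two identities give
$$\langle\mathsf A\psi,\mathsf G\chi\rangle=\langle\psi,\mathsf m^+\chi\rangle,\qquad\langle\mathsf D\psi,\mathsf G\chi\rangle=\langle\psi,\mathsf m'^-\chi\rangle,\qquad\langle\mathsf D\psi,\mathsf m^-\psi\rangle=p_a+g_a^{--}.$$
The first two relations yield (4.3). The first also says that $\mathsf m^-\psi=\mathsf G\mathsf A\psi$, whence
$$\omega\,t\,u_a^-=\langle\mathsf A\psi,\mathsf G\mathsf A\psi\rangle+\omega^2(p_a+g_a^{--})+o(1).$$
By Lemma 4.3, $\mathsf G$ is symmetric, so the first term on the right is real. Taking imaginary parts gives (4.4).

Finally, $\xi\partial_\xi$ weights each jump by $e_is_i$. The paths that jump at $0$ contribute $2\epsilon\kappa(\xi p_{-b/2}+\xi^{-1}p_{b/2})$ to $\langle\Psi,T_N\Psi\rangle$. All $2N$ sites are equivalent under translation by $\epsilon$ combined with $\varphi\mapsto-\varphi$. This gives (4.5). ∎

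## 5. Asymptotic analysis of the impedance

*For large $\xi$ the current leaks to the ground near the origin, so that $u_a$ measures a local field.*

**Proposition 5.1.** *There are functions $\Omega_{a,N}$, independent of $\mu$, such that for large $\xi>0$*
$$\limsup_N\big|u_a(\xi)-\Omega_{a,N}(\kappa\xi)\,\langle V_{a+b/2}\rangle_\mu\big|\le C\xi^{-1/200}.$$
*Moreover $\;0<\liminf_Nu_a(\xi)\le\limsup_Nu_a(\xi)\le C\xi^{1/50}$.*

*Proof.* Put $\lambda=\kappa\xi$ and $\delta=\lambda^{-99/100}$.

Let $Z=W(h,\sigma)$, where $\sigma$ and the Fourier coefficients of $h$ are bounded. By (3.3),
$$\|Z\Psi\|\le C\mathcal N(Z),\qquad\mathcal N(Z)=e^{b^2G(h,h)+b^2G(\sigma',\sigma')}.\tag{5.1}$$
Let $\Psi_K$ be the conditional expectation of $\Psi$ given the Fourier modes up to $K$. Since $\langle\Psi,H_1\Psi\rangle<\infty$, we have $\|\Psi-\Psi_K\|\le CK^{-1/2}$.

Put $\Xi_K=\Psi_K-\Psi_{K/2}$. A monomial factorises as $Z^<\otimes Z^>$ over the modes up to $K$ and above $K$. By (5.1),
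$$\|Z^<\Xi_K\|^2\le\|\Xi_K\|\,\|(Z^<)^2\Xi_K\|\le CK^{-1/2+Cb^2}.\tag{5.2}$$
Summing over dyadic scales gives
$$\|Z(\Psi-\Psi_K)\|\le CK^{-1/5}\mathcal N(Z).\tag{5.3}$$

*Step 1: cutting the ladder.* By Thomson's principle, $u_a$ lies between the energies of the segment $[0,\delta]$ with shorted and with open right end. Their difference $\Delta$ is the energy of the difference $(v,i)$ of the two solutions. This solution has $i_0=0$ and $\langle\psi,v_0\rangle=\Delta$. Lemma 4.2 gives $\sum\lambda\|X_j^{1/2}v_0\|^2\le\Delta$, where the sum runs over even $j$ with $j\epsilon\in[\delta/2,\delta]$.

Let $\mathcal P$ be the least energy needed to send the current $\psi$ through these shunts $\lambda X_j$ placed in parallel. Cauchy–Schwarz gives $\Delta\le(\mathcal P\Delta)^{1/2}$, so $\Delta\le\mathcal P$.

*Step 2: $\mathcal P\le C\lambda^{-1}\delta^{-1-Cb^2}$.* The quantity $\mathcal P^{1/2}$ is a seminorm of $\Psi$. Split $\Psi$ into $\Psi_1$ and the dyadic pieces $\Xi_K$. For each piece, use the optimal flow of the high mode factors, tensored with the low mode factor of the input. By (5.2), it suffices to bound the high mode energy by $C\lambda^{-1}\delta^{-1}(K/\delta)^{Cb^2}$.

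On the high modes, let $\tilde\varphi$ be the primitive of $\dot\varphi$, and put $\phi_j=b(\varphi+\tilde\varphi)(f_j)$. The shunts have conductances $2\epsilon\mathsf z\lambda\,e^{-\phi_j+b\tilde\varphi(f_0)}$. Absorb the common term $b\tilde\varphi(f_0)$ into the input. The input becomes a coherent state of norm at most $1$, which shifts each $\phi_j$ by a real amount $O(b^2\log\delta)$. Also $\mathsf z\,e^{-\phi_j}\ge C^{-1}K^{-b^2}:\!e^{-\phi_j}\!:$. We are left with the vacuum expectation of
$$\Big(\sum_j\epsilon:\!e^{-\phi_j}\!:\Big)^{-1}.$$

By Dirichlet's principle, this expectation can only increase if we add to $\phi_j$ its complex conjugate copy, acting on a second Fock space. The new fields commute. They form a Gaussian vector whose covariance is at most $-4b^2\log(\epsilon+\epsilon|j-l|)+C$. Theorem A.1 bounds the expectation by $C\delta^{-1-Cb^2}$.

*Step 3: removing the $\bar X_j$.* Let $\mathcal U(\Psi)$ be the energy of the shorted segment without the $\bar X_j$, and let $(v,i)$ be its solution. Use $i$ as a trial flow and $v$ as a trial voltage in the full shorted segment. By Lemma 4.2, the two energies differ by at most
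$$\frac{\kappa^2}\lambda\sum_{j\text{ odd}}\|\bar X_j^{1/2}\psi\|^2+\frac{\kappa^2}\lambda\sum_{j\text{ even}}\|\bar X_j^{1/2}v_0\|^2 .$$
Insert $v_0=\lambda\sum_{l\text{ odd}}X_li_l$. By Lemma 4.2 again, the term $(j,l,l')$ is bounded by the expectation in $\psi$ of the positive monomial proportional to $X_l\bar X_jX_{l'}$. By (5.1), the error is at most $C\delta^{-Cb^2}(\delta/\lambda+\lambda\delta^3)$.

*Step 4: freezing the low modes.* The trial flow that uses only the series resistors gives $\mathcal U(\Psi)\le C\lambda\delta^{1-Cb^2}$. With $K=\delta^{-1/4}$, the same flow and (5.3) give
$$|\mathcal U(\Psi)-\mathcal U(\Psi_K)|\le C\lambda\delta^{1-Cb^2}K^{-1/5}.$$

The remaining resistances are positive multiples of $W(f_j,\vartheta_j)$. Absorb $W(f_0,0)^<$ into the input, whose low mode factor becomes $\chi=e^{(a+b/2)\varphi(f_0)^<}\Psi_K$. The low mode factors of the resistances become $Z_j=W(f_j-f_0,\vartheta_j)^<$.

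The function $\tau\mapsto\langle\chi,Z_j^\tau\chi\rangle$ is convex. By (5.1) it is at most $CK^{Cb^2}$ for $|\tau|\le1/(K^2\delta)$. Hence
$$\langle\chi,Z_j^{\pm1}\chi\rangle=\|\chi\|^2+O(K^{-1}).$$
Tensor the optimal flow and voltage of the high mode ladder with $\chi$. The two variational principles give
$$\mathcal U(\Psi_K)=\mathcal U^>\cdot\big(\|\chi\|^2+O(K^{-1})\big),$$
where $\mathcal U^>$ depends on $\lambda$ but not on $\mu$.

By (5.3), $\|\chi\|^2$ equals a Wick constant times $\langle V_{a+b/2}\rangle_\mu+O(K^{-1/5})+o(1)$. Let $\Omega_{a,N}$ be the product of this constant and $\mathcal U^>$. All errors in Steps 1–4 are $O(\lambda^{-1/100+Cb^2})$. This proves the first claim and the upper bound.

*Step 5: the lower bound.* Let $\sigma_0$ be supported near $0$, with $\sigma_0'=f_0-f_*$, where $f_*$ is a smooth density independent of $N$. Take a multiple of $v=W(0,\sigma_0)\psi$ as a constant trial voltage. Its dissipated power is bounded, by (5.1).

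By (3.3), $\langle\psi,v\rangle$ tends to a positive constant times
$$\int e^{2ac}\,\big|\Psi\big(\varphi+2aG(\cdot,0)-i\pi b\sigma_0\big)\big|^2 .$$
This integral is close to $\langle V_a\rangle_\mu>0$ when the support of $\sigma_0$ is small. ∎

## 6. Solution of the Schwinger–Dyson equations

*For large $\mu$, we identify $t$ through the TBA and compute the ratio of the two asymptotic constants of $u_a$.*

### 6.1 Analytic continuation and growth

By (4.2), Proposition 5.1 and Montel's theorem, we may let $N\to\infty$ along a subsequence. We choose it common to the finitely many values of $a$ and $\mu$ under consideration. For $a\ne0$, the convergence of $p_a$ follows from (4.4). Equations (4.3)–(4.5) become exact, and $u_a\not\equiv0$.

Substituting (4.4) into (4.5) gives a linear differential equation for $t$, with coefficients analytic along $\xi>0$. By Pringsheim's theorem, the Laurent series $t$, and then $p_a$, converge on $\mathbb C^*$. Equations (3.6), (4.3) and (4.4) then continue $q$, $u_a$ and $g_a$ to entire functions of $\theta$.

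Write $F_*(x)=F(x+i\pi\tilde\nu/2)$, which corresponds to $\xi>0$. Then $|t(\theta)|\le t_*(x)$, and $t_*$ increases with $|x|$.

**Proposition 6.1.** *The functions $t,q,u_a,g_a$ have order one. For $\mu$ large, $|t|\ge10$ and $|t|\ge C^{-1}e^{\varkappa|x|}$, with $\varkappa>0$, on the strip $\mathcal S=\{\pi\nu/2\le y\le\pi\tilde\nu-\pi\nu/2\}$.*

*Proof.* Take $a=0$. The constants below depend only on $b$.

By (4.2) and Harnack's inequality, $|g|\le Cu_*(x)/d$ on the strip $-\pi\nu/2<y<\pi-\pi\nu/2$, where $d$ is the distance to its boundary. Likewise $\operatorname{Re}(u^++u^-)\ge u_*(x)/C$ on $\mathcal S$, and $u_*(x)\le u_*(0)e^{|x|/\tilde\nu}$. By (4.3), $g_*\asymp u_*/t_*$. The two-constants theorem applied to $g$, followed by (4.3), gives
$$|t(\theta)|\ge C^{-1}\,t_*(|x|+1)^{\varkappa}\qquad\text{on }\mathcal S.\tag{6.1}$$

Average $g_*$ twice over real translations in $[0,\frac12]$, and divide by $Cu_*(0)\cosh^4(\theta/2)$. The result $\mathfrak h$ is bounded by $1$ on $|y|<\pi/2$. A nonnegative superharmonic function $S$ on this strip satisfies $\int_x^{x+1}S\le Ce^{x}S(0)$ for $x\ge0$. For $S=-\log|\mathfrak h|$ this yields
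$$\log t_*(x)\le Ce^{|x|}\big(1+\log t_*(1)\big).$$
So $t$ has order one. The same follows for $p_a$, and then for $q,u_a,g_a$ through their recursions.

By (3.6) and (3.7), on $|y|\le\pi$ we have
$$\log|q|\le\big(C+C\log t_*(1)-c_0\mu^{\tilde\nu/2}\big)e^{|x|}+O(1).$$
The bracket cannot be negative, since $q\not\equiv0$. Hence $t_*(1)\to\infty$ as $\mu\to\infty$. Moreover $t$ is not constant, for otherwise the Fourier transform of (3.6) would give $q=0$. Both lower bounds now follow from (6.1). ∎

For the rest of this section $\mu$ is large. Put $\rho=q^+/q^-$. Then $|\rho|=1$ on $\mathbb R$, and $t=\rho^++1/\rho^-$. Dropping the index $a$, define
$$\mathsf v=\omega u^--g/\rho^-=g\rho^+-\omega^{-1}u^+,\qquad w=e^{-2Qa\theta}q\,\mathsf v.\tag{6.2}$$
The two expressions for $\mathsf v$ agree by (4.3). Use the first in $w^{++}$ and the second in $w^{--}$. Then (4.4) becomes
$$w^{++}+w^{--}-tw=(\omega^{-2}-\omega^2)\,e^{-2Qa\theta}p\,q.\tag{6.3}$$

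For any function $F$, put $F^\circ(\theta)=F(\theta)+F(\theta+i\pi\tilde\nu)$. On $\mathbb R$ we have $u^\circ=2\operatorname{Re}u$, and (4.2) says that $|g^{\circ\pm}|\le u^\circ$.

**Lemma 6.2.** *One has*
$$u^\circ=\omega^{-1}g^{\circ+}/\rho=\omega\rho\,g^{\circ-}.\tag{6.4}$$

*Proof.* Since $p$ is odd in $\xi$, the pair $(u^\circ,g^\circ)$ solves (4.3) and (4.4) with $p=0$. The function $w$ built from it therefore solves (3.6). Its Wronskian $w^+q^--w^-q^+$ is $\varsigma$-periodic, and equals
$$e^{-2Qa\theta}q^+q^-\big(2u^\circ-\omega^{-1}g^{\circ+}/\rho-\omega\rho\,g^{\circ-}\big).$$
Herglotz's theorem gives $\int u^\circ e^{-|x|/\tilde\nu}dx<\infty$. With (3.7), the Wronskian is integrable on $\mathbb R$. It has order one, so it vanishes. Since $|g^{\circ\pm}|\le u^\circ$, this forces (6.4). ∎

### 6.2 Derivation of the thermodynamic Bethe Ansatz

**Proposition 6.3.** *The function $\rho$ has neither zeros nor poles in $|y|\le\pi\tilde\nu$. One has $|\rho|\ge1$ for $0\le y\le\pi\tilde\nu$, and $|\rho|\ge|t^-|-1\ge9$ for $\pi\nu\le y\le\pi\tilde\nu$.*

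*Proof.* Take $a=0$. By (6.4), $\mathcal F=g^\circ/q^2$ is $\varsigma$-periodic, and $\mathcal F^+=u^\circ/|q^+|^2$ on $\mathbb R$. It is not zero. Otherwise $u$ would be a combination of $\xi$ and $1/\xi$, contrary to Proposition 5.1.

*Step 1: factorising $q$.* For a product $F=e^{2n\theta/\nu}\prod_z(1-e^{\pm2(\theta-z)/\nu})$ with $|\operatorname{Im}z|\le\pi\nu/2$, put
$$F^\sharp=\xi^{2n}\prod_z\big(1-e^{\pm2(\theta-z)/\tilde\nu}\big).$$
By Proposition 6.1, $t$ is a positive multiple of $\tilde t^{\,\sharp}$ for such a product $\tilde t$.

Multiply the quantum dilogarithms (A.2) attached to the factors of $t$. We obtain a function $\Sigma$ without zeros or poles in $\mathcal S_1=\{\pi\nu/2\le y\le3\pi\nu/2\}$, such that
$$\Sigma^{++}=t\,\Sigma,\qquad|\Sigma^+|^{-2}=\text{const}\cdot|\tilde t^+|\ \text{ on }\mathbb R.$$

On the line $y=\pi\nu/2$ we have $|q^{--}/q|=1$. So $\mathsf J=\log\big(1-q^{--}/(tq)\big)$ is well defined there, and it decays exponentially. Integrating along that line, put
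$$\Upsilon(\theta)=\frac1{2\pi i\nu}\int\mathsf J(\theta')\coth\frac{\theta-\theta'}\nu\,d\theta'.$$
Then $\Upsilon^{++}-\Upsilon=\mathsf J$, and $\Upsilon$ is bounded in $L^2+L^\infty$ on the horizontal lines of $\mathcal S_1$. Consequently $\mathsf f=qe^{-\Upsilon}/\Sigma$ extends to a $\varsigma$-periodic entire function of order one.

Put $\mathsf f^*(\theta)=\overline{\mathsf f(\bar\theta)}$. The functions $\mathcal F\mathsf f^2$ and $\mathcal F\mathsf f^{*2}$ are entire, and hence so is $\hat{\mathcal F}=\mathcal F\mathsf f\mathsf f^*$. On $\mathbb R$,
$$\hat{\mathcal F}^+=\text{const}\cdot u^\circ\,|\tilde t^+|\,e^{-2\operatorname{Re}\Upsilon^+}.\tag{6.5}$$

*Step 2: the zeros of $\hat{\mathcal F}$ are real and simple, modulo $\varsigma$.* Zeros on the line $y=\pi\nu/2$ have even order, and we split them evenly between $y=\pm\pi\nu/2$.

The multiplier $\sinh(\pi\nu k/2)/\sinh(\pi\tilde\nu k/2)$ is the convolution with
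$$\frac{\sin\pi b^2}{\pi\tilde\nu\,\big(\cosh(2x/\tilde\nu)+\cos\pi b^2\big)},$$
a positive kernel of mass $b^2$. Factor by factor, it maps $\log|F^+|$ to $\log|F^\sharp_*|$. Apply it to the logarithm of (6.5), and use Jensen's inequality and Herglotz's theorem. For $\Lambda=\hat{\mathcal F}^\sharp$ we get
$$|\Lambda_*|\le C\,t_*\,u_*^{b^2},\qquad\text{hence}\qquad|\Lambda_*g_*|\le Cu_*^{1+b^2}.$$

On $\mathbb R$, $\Lambda$ changes sign exactly where $g^\circ=2\operatorname{Re}g$ does. Suppose that $\hat{\mathcal F}$ has a pair of conjugate zeros $z,\bar z$, or a multiple real zero $z=\bar z$. Then
$$\frac{\xi^3\Lambda g}{(1+\xi^2e^{-2z/\tilde\nu})(1+\xi^2e^{-2\bar z/\tilde\nu})}$$
is real for $\xi>0$, and by Proposition 5.1 it tends to $0$ at both ends of this half-line. Its imaginary part has constant sign for $\xi\in i\mathbb R_+$. By Lemma A.4 it vanishes identically, which is absurd.

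*Step 3: $1/\rho$ has no pole in $0\le y\le\pi\nu$.* Let $q$, and hence $\mathsf f$, vanish to order $n\ge1$ at $z\in\mathcal S_1$.

If $z-\varsigma$ were real, $\mathcal F$ would be regular there, and $\hat{\mathcal F}$ would have a multiple zero. So $z-\varsigma$ is not real, and $\hat{\mathcal F}(z)\ne0$. Since $\hat{\mathcal F}^2=\mathcal F\mathsf f^2\cdot\mathcal F\mathsf f^{*2}$, the function $\mathcal F$ has a pole of order $2n$ at $z$, and hence at $z-\varsigma$. As $\mathcal Fq^2$ is entire, $q$ vanishes to order at least $n$ at $z-\varsigma$.

*Step 4: conclusion.* On the line $y=\pi\nu$ we have $|\rho|\ge|t^-|-1\ge9$. By Step 3 and PL, $|1/\rho|\le1$ for $0\le y\le\pi\nu$. The recursion $\rho^{++}=t^+-1/\rho$ then gives the stated bounds, and shows that there are no poles with $\pi\nu\le y\le\pi\tilde\nu$.

A remaining pole would have the form $z+\varsigma/2$, with $q(z)=0$ and $|\operatorname{Im}z|<\pi\nu/2$. By (3.6), $q^{--}/q^{++}=-1$ at $z$ and at $\bar z$. But $|q^{--}/q^{++}|=|\rho^+\rho^-|^{-1}$ equals $1$ on $\mathbb R$ and is at most $1/9$ on $y=\pi\nu/2$. It is therefore less than $1$ in between. So $z$ is real, which contradicts $q>0$. The lower half-strip follows by conjugation. ∎

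**Corollary 6.4.** *There is $r\ge4c_0\mu^{\tilde\nu/2}\sin\pi\nu$ such that $\rho=\mathcal Q^+/\mathcal Q^-$, with $\mathcal Q$ given by (2.1) and (2.2). Moreover $\mathfrak n(\theta)=\rho(\theta-i\pi\tilde\nu/2)/\rho(\theta+i\pi\tilde\nu/2)$.*

*Proof.* The zeros of $q$ in $|y|\le\pi-\pi\nu/2$ repeat with period $\varsigma$. Divide them out by a real periodic product. This gives a solution $\mathcal Q$ of (3.6), of order one, without zeros in that strip.

Both functions $\mathcal Q(\theta\pm i\pi\tilde\nu/2)$ solve one and the same difference equation. Their Wronskian
$$\mathcal Q(\theta+\tfrac{i\pi}2)\,\mathcal Q(\theta-\tfrac{i\pi}2)-Y(\theta),\qquad Y(\theta):=\mathcal Q(\theta+\tfrac{i\pi}2-\varsigma)\,\mathcal Q(\theta-\tfrac{i\pi}2+\varsigma),$$
is $\varsigma$-periodic. The ratio of its second term to its first is the quotient of values of $\rho$ in the statement. It is at most $1/81$ in modulus for $|y|\le\pi\nu/2$. On $\mathbb R$ it is even and tends to $0$.

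The Wronskian thus has no zeros, so it is a positive multiple of some $e^{2n\theta/\nu}$. Dividing $\mathcal Q$ by its square root makes it equal to $1$, and changes at most the sign of $t$. Then
$$\log\mathcal Q(\theta+\tfrac{i\pi}2)+\log\mathcal Q(\theta-\tfrac{i\pi}2)=\log(1+Y).$$
The only $i\pi$-antiperiodic terms compatible with order one are $e^{\pm\theta}$. As $Y$ is even, we obtain (2.2), and then (2.1). The sign of $t$ has not changed, because $\mathcal Q>0$ on the imaginary segment and $t_*(0)>0$.

Finally, $q/\mathcal Q$ is periodic of order one, so it cannot decay along $\mathbb R$. Comparing (2.2) with (3.7) gives the bound on $r$. ∎

### 6.3 The shift relation

Put $\zeta=e^{2\pi ia/Q}$.

**Lemma 6.5.** *Let $F\not\equiv0$ be holomorphic and $O(e^{3|x|/2})$ on $|y|\le\pi/2$. Suppose that, on $\mathbb R$,*
$$F(\theta+\tfrac{i\pi}2)-F(\theta-\tfrac{i\pi}2)=\zeta\,\mathcal B\,F(\theta+\tfrac{i\pi}2-\varsigma)-\zeta^{-1}\overline{\mathcal B}\,F(\theta-\tfrac{i\pi}2+\varsigma),\tag{6.6}$$
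*and that $D_{\mathcal B}(a\pm b/2)\ne0$. Then $F$ has nonzero limits $c_\pm$ as $x\to\pm\infty$, and*
$$c_+/c_-=D_{\mathcal B}(a+b/2)/D_{\mathcal B}(a-b/2).$$

*Proof.* Let $\Delta$ be the left side of (6.6). It decays faster than any exponential. By Plemelj's formula and Liouville's theorem,
$$F(\theta)=c_-+\frac1{2\pi i}\int\big(1+\tanh(\theta-\theta')\big)\Delta(\theta')\,d\theta',\qquad c_+=c_-+\frac1{\pi i}\int\Delta .$$
Insert this in (6.6), and use $\coth z\pm1=e^{\pm z}/\sinh z$. With $\mathsf e=\zeta\mathcal B-\zeta^{-1}\overline{\mathcal B}$, we get
$$(1-e^{\theta}\mathcal K_{a-b/2}e^{-\theta})\Delta=c_-\mathsf e,\qquad e^{-\theta}\mathcal K_{a+b/2}e^{\theta}=e^{\theta}\mathcal K_{a-b/2}e^{-\theta}-\frac{\mathsf e\otimes1}{\pi i}.$$
The first relation shows that $c_-\ne0$. The formula for the determinant of a rank one perturbation then gives the ratio. ∎

**Proposition 6.6.** *Let $b/4\le|a|\le b$. Then $u_a\sim c_\pm\xi^{2a/Q}$ as $x\to\pm\infty$, on closed substrips of $0<y<\pi\tilde\nu$. Moreover*
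$$\frac{c_+}{c_-}=\frac{D_{\mathcal B}(a+b/2)}{D_{\mathcal B}(a-b/2)}$$
*both for $\mathcal B=\mathfrak n$ and for $\mathcal B=\overline{\mathcal A}$, where $\mathcal A$ is the amplitude (A.1).*

*Proof.* For $\pi\nu\le y\le\pi/2+\pi\nu$, (6.2) and Propositions 5.1 and 6.3 give $\mathsf v=O(e^{|x|/40})$. By (6.4), replacing $u$ and $g$ in (6.2) by their translates by $i\pi\tilde\nu$ turns $\mathsf v$ into $-\mathsf v$. So the same bound holds on the reflected strip, and by PL it holds in between.

Let $\uparrow$ and $\downarrow$ denote translation by $\pm i\pi\tilde\nu/2$, and put $\{F_1,F_2\}=F_1^+F_2^--F_1^-F_2^+$. Since $p$ is odd, (6.3) shows that
$$e^{i\pi a/b}\{w_\uparrow,\mathcal Q_\downarrow\}+e^{-i\pi a/b}\{w_\downarrow,\mathcal Q_\uparrow\}$$
is $\varsigma$-periodic, where $w$ is now built from $\mathcal Q$ instead of $q$. This function is $O(e^{-2Qax+|x|/40})$ on $\mathbb R$. Since $\frac12\le2Q|a|\le3$, it vanishes.

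Written out, this is (6.6) for $F=e^{-2ab\theta}\mathsf v$ and $\mathcal B=\mathfrak n$. The determinants are nonzero because $\mathfrak n\le1/81$. Near the middle of the upper strip, $g/u\to0$ as $x\to\pm\infty$, so $\mathsf v\sim\omega u^-$. Lemma 6.5 and Vitali's theorem give the asymptotics of $u_a$, and the formula for $\mathcal B=\mathfrak n$.

For the second formula, define
$$\log\Gamma_r=-\frac{r\cosh\theta}{2\cos(\pi\nu/2)}+\Big[\frac{2\sinh(\pi\nu k/2)}{\sinh\pi k}\Big]L,\qquad F=e^{-2ab\theta}\,\frac{g_\uparrow}{\Gamma_r}.$$
Comparing Fourier multipliers, one finds
$$\frac{\Gamma_r(\theta+\frac{i\pi}2)}{\Gamma_r(\theta-\frac{i\pi}2)}=\rho^2,\qquad\frac{\Gamma_r(\theta+\frac{i\pi}2-\varsigma)}{\Gamma_r(\theta-\frac{i\pi}2)}=\overline{\mathcal A},\qquad t_*\Gamma_r\to1\ \text{ as }x\to\pm\infty.$$
The second equality in (6.4) is therefore (6.6) with $\mathcal B=\overline{\mathcal A}$. By (4.3), the limits of $F$ along $\mathbb R$ are the same nonzero multiple of $c_+$ and $c_-$.

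It remains to check the growth of $F$. On the curves $\cos y=e^{-|x|}$, the bound $|g|\le Cu_*/d$ gives $F=O(e^{|x|})$. By PL this holds between the curves and $\mathbb R$. Equation (6.6) carries the bound to lines just outside $|y|\le\pi/2$, and PL then gives it on the closed strip. The determinants are nonzero by Theorem A.2. ∎

**Corollary 6.7.** *For large $\mu$, the number $r\mu^{-\tilde\nu/2}$ does not depend on $\mu$. For $b/4\le a\le b$ and both choices of $\mathcal B$, neither does*
$$\mu^{2a/Q}\,\frac{\langle V_{a+b/2}\rangle_\mu}{\langle V_{a-b/2}\rangle_\mu}\cdot\frac{D_{\mathcal B}(a-b/2)}{D_{\mathcal B}(a+b/2)}.\tag{6.7}$$

*Proof.* Compare two values of $\mu$ along a common subsequence, and let $\Omega_a=\limsup\Omega_{a,N}$. Combine Propositions 5.1 and 6.6 with $u_a(1/\xi)=u_{-a}(\xi)$. As $\lambda\to\infty$,
$$c_\pm\,(\lambda/\kappa)^{\pm2a/Q}\sim\Omega_{\pm a}(\lambda)\,\langle V_{a\pm b/2}\rangle_\mu .$$
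Taking the quotient proves the claim about (6.7).

By (4.4), $p_{\mp b/2}/t$ is asymptotic to a constant multiple of $u_{\mp b/2}$, the constant depending only on $b$. So (4.5) and $\langle V_0\rangle_\mu=1$ give
$$\xi\partial_\xi\log t\sim C_b\,\lambda\,\Omega_{-b/2}(\lambda).$$
By Corollary 6.4, the left side is asymptotic to $C_b'\,r\,(\lambda/\kappa)^{\tilde\nu}$. Hence $r\kappa^{-\tilde\nu}$ is independent of $\mu$. ∎

## 7. The reflection relation and the end of the proof

*Liouville theory provides the second period in $a$.*

**Proposition 7.1.** *The function $a\mapsto\langle V_a\rangle_\mu$ is holomorphic in a neighbourhood of $[-Q/2,Q/2]$. Near $a=Q/2$,*
$$\langle V_a\rangle_\mu=\mu^{(Q-2a)/b}\,\mathsf R(a)\,\langle V_{Q-a}\rangle_\mu,$$
*where $\mathsf R$ does not depend on $\mu$.*

*Proof.* Let $\langle\cdot\rangle^{\varrho}$ be the path measure with the interaction removed from the disc of radius $\varrho$ about the insertion. We do not renormalise it. Let $\varphi^\varrho$ be the field on the boundary of that disc. With $\mathcal L_a$ as in Theorem A.3, put
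$$A_\varrho(a)=\varrho^{2a^2-2aQ}\big\langle\mathcal L_a(\varphi^\varrho+Q\log\varrho)\big\rangle^{\varrho}.$$
For $0\le a<Q/2$, this is the expectation of $V_a$ when only $\mathcal M_-$ is removed from the disc. It therefore tends to $\langle V_a\rangle_\mu$ as $\varrho\to0$. Each $A_\varrho$ satisfies the reflection relation. Since $\langle V_a\rangle_\mu$ is even, it suffices to prove uniform convergence near each $a_0\in[0,Q/2]$.

Let $O$ be the annulus between the radii $\varrho$ and $2\varrho$. The Markov property and analytic continuation give
$$A_\varrho-A_{2\varrho}=\varrho^{2a^2-2aQ}\Big\langle\mathcal L_a(\varphi^\varrho+Q\log\varrho)\,e^{-\mu\mathcal M_+(O)}\big(e^{-\mu\mathcal M_-(O)}-1\big)\Big\rangle^{2\varrho}.$$

Bound the last factor by $\mu\mathcal M_-(O)$, and drop the remaining interaction on a fixed slab. Under the resulting mixture of free fields, the mean $c$ of $\varphi^\varrho$ is Gaussian with variance $\log(1/\varrho)+O(1)$. The other modes have a density that stays bounded in every $L^p$ as $\varrho\to0$. Moreover $\mathcal M_-(O)$ equals $\varrho^{2bQ}e^{-2bc}$ times a variable with bounded fourth moment. These facts persist under exponential tilts of $c$.

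By Theorem A.3, $|\mathcal L_a|\le\Theta\sum_\alpha e^{\alpha c}$ with $\Theta$ bounded in $L^2$. Here $\alpha$ takes two values: $Q$, and a number slightly below $2a_0$. Hölder's inequality bounds $|A_\varrho-A_{2\varrho}|$ by two powers of $\varrho$, with exponents
$$\big(\alpha Q-\tfrac12\alpha^2\big)-\operatorname{Re}(2aQ-2a^2)+2b\alpha+2 .$$
For $a$ near $a_0$, both exponents exceed $1$. Summing over dyadic $\varrho$ proves the convergence. ∎

*Proof of Theorem 2.1.* By Corollary 6.7, $r=m_0\mu^{\tilde\nu/2}$ for large $\mu$. We use this formula to define $r$ for all $\mu$. For either choice of $\mathcal B$, put
$$\mathcal X_\mu(a)=\mu^{\tilde\nu a^2}\,\langle V_a\rangle_\mu\,\frac{D_{\mathcal B}(0)}{D_{\mathcal B}(a)}.$$
The function $D_{\mathcal B}$ is entire and $Q$-periodic. It is even, because $\mathcal B(-\theta)=\overline{\mathcal B(\theta)}$.

For large $\mu$ and $\mu'$, the quotient $\mathcal X_\mu/\mathcal X_{\mu'}$ is even and meromorphic near $[-Q/2,Q/2]$. By (6.7) it has period $b$, and so it extends along $\mathbb R$. By Proposition 7.1 it is invariant under $a\mapsto Q-a$, and so it has period $Q$. If $b^2$ is irrational, it is therefore constant. Its value at $a=0$ is $1$.

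We now remove the restriction to large $\mu$. The Feynman–Kac formula is holomorphic in $\operatorname{Re}\mu>0$ and continuous in $b$. By hypercontractivity and Lemma 3.2, this holds for $e^{-H}$ as an operator from $L^2$ to $e^{-|c|}L^3$. For $|a|\le2b$,
$$\langle V_a\rangle_\mu=\frac1{2\pi}\Big\langle\Psi,\int_{\mathbb T}:\!e^{2a\varphi}\!:dx\;\Psi\Big\rangle .$$
Since $E$ is simple, this is real analytic in $\mu$ and continuous in $b$. The determinants are real analytic in $r$, by the implicit function theorem applied to (2.1). So $\mathcal X_\mu(a)$ is independent of $\mu>0$, first for small $a$, and then for $|a|<Q/2$ by analyticity.

For rational $b^2$, take irrational $b_k^2\to b^2$. By Corollary 6.4 we may assume that $m_0(b_k)$ converges to some $m_0'\in(0,\infty]$. If $m_0'=\infty$, then $\mu^{\tilde\nu a^2}\langle V_a\rangle_\mu$ is independent of $\mu$. This contradicts (6.7), because the quotient of determinants for $\mathcal B=\mathfrak n$ depends on $r$, as its first Fredholm coefficient shows. So $m_0'$ is finite, and the identity passes to the limit with $m_0=m_0'$.

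Finally, the scaling relation of §2.1 gives
$$\langle V_a\rangle_{R,\mu}=\mu^{-\tilde\nu a^2}\,\mathcal X(a)\,\frac{D_{\mathcal B}(a)}{D_{\mathcal B}(0)},\qquad r=m_0\,\mu^{\tilde\nu/2}R .$$
Both determinants tend to $1$ as $r\to\infty$, so the prefactor is the same for the two choices of $\mathcal B$. Call it $\mathcal G(a)$, and put $2\pi m=m_0\mu^{\tilde\nu/2}$. Theorem A.2 completes the proof. ∎

## Appendix. Results used in the analysis

**Theorem A.1** (see [RV]). *The total mass of a subcritical Gaussian multiplicative chaos has negative moments of all orders. By Kahane's inequality, these moments increase with the covariance. In particular, on an arc of length $\delta$, a Riemann sum chaos whose covariance is at most $-4b^2\log(\epsilon+|x-x'|)+C$ has negative first moment at most $C\delta^{-1-Cb^2}$.*

**Theorem A.2** (Wang [W], Theorem 2.1 and Corollary 2.2). *Let*
$$\log\mathcal A=ir\sinh(\theta+\varsigma/2)+\Big[e^{-\pi\nu k/2}\,\frac{4\sinh(\pi\nu k/2)\sinh(\pi\tilde\nu k/2)}{\sinh\pi k}\Big]L.\tag{A.1}$$
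*For real $a$ one has $D_{\overline{\mathcal A}}(a)>0$, and, along odd $N$,*
$$\Big(\frac r{c_bN}\Big)^{2a^2}\frac{\mathfrak z_N(a,r)}{\mathfrak z_N(0,r)}\longrightarrow\frac{D_{\overline{\mathcal A}}(a)}{D_{\overline{\mathcal A}}(0)}.$$

The coupling of [W] is our $1/b$, which leaves $\mathfrak z_N$ unchanged. Its parameters are $\alpha=2a$ and $\phi=\pi\nu$. Formula (A.1) is its amplitude, with the Cauchy integrals evaluated by
$$\frac1{2\pi i}\int e^{ikx}\coth(x-i\psi)\,dx=\frac{e^{-k\psi}}{1-e^{-\pi k}},\qquad0<\psi<\pi .$$
Its operator becomes (2.3) after transposition and conjugation by $|\mathcal A|^{1/2}$.

**Theorem A.3** (Baverez, Guillarmou, Kupiainen, Rhodes, Vargas [BGKRV], Theorem 1.2). *For $a<Q/2$, let*
$$\mathcal L_a(\varphi)=e^{2ac}\,\mathbb E_\varphi\exp\Big(-\mu\int_{\mathbb D}|z|^{-4ab}:\!e^{2b\varphi(z)}\!:d^2z\Big),$$
*where the expectation is over the free field on the unit disc with boundary value $\varphi$. Then $e^{-Qc}\mathcal L_a$ extends to an entire function of $a$, with values in $e^{-\beta\min(c,0)}L^2$ for $\beta>|2\operatorname{Re}a-Q|$. Near $Q/2$ it satisfies $\mathcal L_a=\mu^{(Q-2a)/b}\,\mathsf R(a)\,\mathcal L_{Q-a}$, with $\mathsf R$ independent of $\mu$.*

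**The quantum dilogarithm** [F]. There is a meromorphic function $\mathsf S$, without zeros or poles in $0<y<\pi$, which tends to $1$ exponentially as $x\to-\infty$, and such that
$$\mathsf S(\theta+\varsigma)=(1-e^{2\theta/\tilde\nu})\,\mathsf S(\theta),\qquad\mathsf S(\theta+\varsigma/2)\,\mathsf S^*(\theta-\varsigma/2)=(1+e^{2\theta/\nu})^{-1}.\tag{A.2}$$
Its logarithm grows at most quadratically. The function $1/\mathsf S(i\pi-\theta)$ satisfies (A.2) with $-\theta$ in the exponentials. Their quotient accounts for a factor $\xi^2$, and $t_0^{\theta/\varsigma}$ accounts for a constant $t_0>0$.

**Lemma A.4.** *Let $F$ be entire of order one in $\theta$. Suppose that $F$ is real for $\xi>0$, that it tends to $0$ at both ends of this half-line, and that $\operatorname{Im}F\ge0$ for $\xi\in i\mathbb R_+$. Then $F=0$.*

*Proof.* View $F$ on the upper half-plane of $\mathsf x=\xi^2$. Fix $w$ with $\operatorname{Im}w<0$. Let $\Pi$ be the genus zero product over the zeros of $F-w$ in that half-plane and over their conjugates. It is positive on $\mathbb R\setminus\{0\}$.

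The function $F_1=(F-w)/\Pi$ has no zeros. After multiplying $\Pi$ by an even power of $\mathsf x$, its boundary argument lies in $(0,\pi)$. Let $F_2$ be the Herglotz function with this boundary argument. By reflection, $\log(F_1/F_2)$ is a Laurent series. Its real part has means $o(|\mathsf x|^{\pm1})$ at infinity and at zero, so it is constant.

Hence $-1/F_1$ is a Herglotz function. On $\mathsf x>0$ its imaginary part is comparable to $\Pi$, so
$$\int_0^\infty\frac{\Pi(\mathsf x)}{1+\mathsf x^2}\,d\mathsf x<\infty.$$
Thus $\Pi$ is a Laurent polynomial, and in fact a constant.

So $F$ omits the lower half-plane. It is therefore a Herglotz function, and is monotone on $\mathsf x>0$. Both of its limits there vanish, so $F=0$. ∎
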